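\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
{\theoremstyle{definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{rem}[thm]{Remark}}

\newcommand{\rb}{\mathbb{R}}
\newcommand{\cb}{\mathbb{C}}
\newcommand{\zb}{\mathbb{Z}}
\newcommand{\ztwo}{\mathbb{Z}/2\mathbb{Z}}
\newcommand{\dl}{\mathcal{D}}
\newcommand{\gl}{\mathcal{G}}
\newcommand{\ol}{\mathcal{O}}
\newcommand{\undl}{\underline}
\newcommand{\crs}{\operatorname{cr}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\sign}{\operatorname{sign}}

\begin{document}

\title[Real nodal curves and hyperbolic real parts]
{Real nodal curves on surfaces with hyperbolic real part}
\author{Claude}
\date{Autonomous unpublished manuscript}

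\begin{abstract}
The genus $g$ Welschinger invariants of Shustin and Brugall\'e need a real surface
with at least $g+1$ real components. In this paper, we obtain lower bounds in arbitrary genus
from a single real component $L$ of negative Euler characteristic.
Every real linear system of dimension $\delta$ without excessively singular members contains
at least $|\chi(L)|^\delta/\delta!$ pairwise non-homotopic real curves with $\delta$ essential crossings,
and the constant $1/\delta!$ is optimal. As an application, there are topological types of real surfaces
of large degree in $\cb P^3$ for which asymptotically at least $8/27$ of the tritangent planes are always real.
\end{abstract}

\maketitle

\section{Introduction}

Let $(X,\tau_X)$ be a non-singular real projective surface.
A connected component of $\rb X$ is called \textit{hyperbolic} if its Euler characteristic is negative.
Let $L_1,\ldots,L_s$ be distinct hyperbolic components, orientable or not, and let $L=L_1\cup\ldots\cup L_s$.
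For a real curve $C\subset X$, denote by $\delta_L(C)$ the sum of the $\delta$-invariants of the singular points
of $C$ lying in $L$. We put $\delta_L(C)=\infty$ if $C$ is not reduced at some point of $L$.
When $\delta_L(C)$ is finite, the real points of the normalization of $C$ over $L$ form a finite
union of circles mapped to $L$. The \textit{class} $[C]$ is the collection of the unoriented free homotopy
classes of those circles which are not contractible.
The \textit{crossing number} $\crs_i[C]$ is the least number of double points in $L_i$
of a generic immersed representative of $[C]$, and $\crs=\crs_1+\ldots+\crs_s$.
A real node is called \textit{hyperbolic} if both of its branches are real.
Thus a curve with exactly $\delta$ nodes and $\crs[C]=\delta$ has only hyperbolic nodes,
and no homotopy in $L$ can decrease their number.

The basic question of real enumerative geometry on $X$ is how many real curves of given class and genus must
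pass through a generic real configuration of points.
In genus $0$, lower bounds come from the invariants of Welschinger \cite{wel},
whose non-vanishing for the plane is due to Itenberg-Kharlamov-Shustin \cite{iks},
and from the signed count of Kharlamov-R\u{a}sdeaconu \cite{kr} on $K3$ surfaces.
In positive genus the count with Welschinger signs depends on the configuration
(see \cite{iks}, and \cite{ss} for recent results near the tropical limit).
E. Shustin \cite{shu} recovered invariance in genus $g$ on del Pezzo surfaces
by distributing the points, with prescribed parities, among $g+1$ real components.
E. Brugall\'e \cite{bru} extended these invariants to real symplectic $4$-manifolds,
and Y. Ding \cite{ding} found a formula lowering the genus by one
when a real surgery removes a spherical component.
None of these invariants is defined in positive genus when $\rb X$ is connected.
For a general surface, the only lower bound that we know of in the literature concerns curves with one node.
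It is Kharlamov's computation of the Euler characteristic by means of a pencil
(see \cite{dk} and \cite[Section 4]{iks}).

The main purpose of this paper is to give a lower bound of this kind for any number of nodes.
It needs no assumption on the Kodaira dimension of $X$, on the ampleness of the linear system,
or on the reality of its base points.

\begin{thm}\label{thm:main}
Let $\Lambda$ be a real linear system of dimension $\delta\geq1$ on $X$.
Suppose that $\delta_L(C)\leq\delta$ for every real curve $C\in\Lambda$.
Then for any non-negative integers $\delta_1,\ldots,\delta_s$ with sum $\delta$,
the real curves $C\in\Lambda$ such that $\delta_L(C)=\delta$ and $\crs_i[C]=\delta_i$ for all $i$
realize at least
\begin{equation}\label{eq:main}
\prod_{i=1}^{s}\frac{|\chi(L_i)|^{\delta_i}}{\delta_i!}
\end{equation}
distinct classes. In particular, the real curves of $\Lambda$ realize at least
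$$
\frac{|\chi(L)|^\delta}{\delta!}
$$
distinct classes of crossing number $\delta$.
For every $\delta$, this last statement becomes false if $1/\delta!$ is replaced by a larger constant.
\end{thm}

The hypothesis says that $\Lambda$ contains no real curve which is more singular than the dimension count allows.
It holds in the usual enumerative problems.

\begin{cor}\label{cor:enum}
Let $\dl$ be a $\delta$-very ample real line bundle on $X$, and let $\undl p$ be any generic
real configuration of $\dim|\dl|-\delta$ points, with any number of conjugate pairs.
Then at least $|\chi(L)|^\delta/\delta!$ real $\delta$-nodal curves of $|\dl|$ pass through $\undl p$
and have only hyperbolic nodes.
\end{cor}

These curves are irreducible as soon as $A\cdot B>\delta$ for every decomposition of $\dl$ into
non-zero effective divisors $A$ and $B$.
When $|\chi(L)|$ is comparable with the Chern numbers of $(X,\dl)$, the bound is a positive proportion
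of the number of complex solutions. This happens for the tritangent planes of surfaces in $\cb P^3$
(Example \ref{exa:tri}). On $K3$ surfaces Theorem \ref{thm:main} applies in every genus (Example \ref{exa:k3}).

The proof has two parts. We fix a hyperbolic metric on $L$ and $\delta$ auxiliary points $\undl x$,
and attach to each class a weight $W_{\undl x}\in\ztwo$.
The weights of the $\delta$-nodal curves in a general linear system add up to $1$ (Proposition \ref{prop:parity}).
On the other hand, each node accounts for an area at most $2\pi$, so that a given class has non-zero weight
only for a small proportion of the choices of $\undl x$ (Proposition \ref{prop:measure}).

Bounding a degree by a straightened area is the usual proof of Kneser's inequality \cite{kne}.
Gromov \cite{gro} and Costantino-Thurston \cite{ct} used simplicial and hyperbolic volume to bound from below
the number of most singular fibers of a smooth map (see also \cite{ak}), and Theorem \ref{thm:main}
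is in the same spirit. Here the relevant degree is used only modulo $2$, and we argue directly.
Our weights are built from a twisted form of the operations of Goldman \cite{gol} and Turaev \cite{tur} on loops.

\begin{rem}
Theorem \ref{thm:main} also holds for linear systems of smooth sections on a closed surface.
See the Appendix for the statement.
\end{rem}

\begin{rem}
Theorem \ref{thm:main} does not settle the question above in general.
It says nothing when $\rb X$ has no hyperbolic component, and so leaves open the existence of
irreducible real plane curves of degree $d$ and genus $g$ through $3d-1+g$ generic real points.
Moreover, if $L$ is connected and $\delta\geq e|\chi(L)|$, it provides only one curve.
\end{rem}

\section{Multi-loops and linear systems}

\subsection{Multi-loops on hyperbolic surfaces}\label{subsec:loops}

Fix a metric of curvature $-1$ on $L$, so that $\area(L_i)=2\pi|\chi(L_i)|$.
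The union $\gl\subset L$ of all closed geodesics has area zero.

A \textit{multi-loop} is a piecewise smooth map $\gamma$ from a finite disjoint union of circles to $L$.
We also write $\gamma$ for its image.
Its \textit{class} $[\gamma]$ is the collection, with repetitions, of the unoriented free homotopy classes
of its non-contractible components. Denote by $G(\gamma)$ the union of the corresponding closed geodesics.
A multi-loop is \textit{generic} if it is an immersion whose multiple points are transverse double points.
These points are called \textit{crossings}.

A \textit{filling} of $\gamma$ consists of a map of a disc bounding each contractible component,
and of a free homotopy from each other component to its closed geodesic, which may be multiply covered.
For $x\notin\gamma\cup G(\gamma)$, denote by $\Phi_x(\gamma)\in\ztwo$ the degree modulo $2$ of a filling at $x$.

\begin{lem}\label{lem:filling}
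The number $\Phi_x(\gamma)$ does not depend on the filling.
If $h$ is a homotopy between two multi-loops $\gamma$ and $\gamma'$ which avoid $x$, then
$\Phi_x(\gamma)+\Phi_x(\gamma')$ is the degree modulo $2$ of $h$ at $x$.
\end{lem}

\begin{proof}
Two fillings of the same component glue, after a rotation along the geodesic, to a map
from a sphere or a torus to some $L_i$. Abelian subgroups of $\pi_1(L_i)$ are cyclic.
Hence this map lifts to a non-compact connected covering of $L_i$, and its degree modulo $2$ is zero.
For the second statement, note that $h$ followed by a filling of $\gamma'$ is a filling of $\gamma$.
\end{proof}

\begin{lem}\label{lem:area}
Let $\gamma$ be a piecewise geodesic multi-loop, and let $\kappa$ be the sum of its exterior angles,
each taken in $[0,\pi]$. Then
$$
\area\{x\,|\,\Phi_x(\gamma)=1\}\leq\kappa.
$$
\end{lem}

\begin{proof}
We may assume that $\gamma$ has one component, parametrized by arc length.
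Lift it to a loop in the covering associated to the subgroup which it generates.
If $\gamma$ is not contractible, this covering is an annulus or a M\"obius band,
and we denote by $A$ its core geodesic. Otherwise it is the hyperbolic plane,
and we denote by $A$ a point outside the lifted loop. Let $r$ be the distance to $A$.
Moving each point of the loop along the shortest segment to $A$, and then moving inside $A$, gives a filling.
It is enough to show that the area of this filling is at most $\kappa$.

Outside $A$, let $\alpha\in[0,\pi]$ be the angle between the velocity of the loop and the gradient of $r$,
so that $r'=\cos\alpha$. The metric is $dr^2+\cosh^2r\,du^2$ in the first case and $dr^2+\sinh^2r\,du^2$ in the second.
The filling therefore sweeps out area at the rate
$$
\tanh r\,\sin\alpha\qquad\text{or}\qquad\tanh(r/2)\,\sin\alpha
$$
respectively. Along a geodesic arc we have
$$
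\alpha'=-\tanh r\,\sin\alpha\qquad\text{or}\qquad\alpha'=-\coth r\,\sin\alpha
$$
respectively. So in both cases the area swept out along an arc is at most the decrease of $\alpha$ along it.

At the points of $A$, define the incoming and outgoing values of $\alpha$ by the one-sided derivatives of $r$.
The first is at least $\pi/2$ and the second is at most $\pi/2$, so $\alpha$ does not increase there.
At a corner outside $A$, it increases by at most the exterior angle.
As the loop is closed, the total decrease of $\alpha$ equals its total increase, which is at most $\kappa$.
\end{proof}

\subsection{Weights of multi-loops}\label{subsec:weights}

A \textit{double point} $\nu$ of $\gamma$ is an unordered pair of distinct points of the domain with the same image.
Cut the domain at these two points. There are two other ways to glue the four ends in pairs,
and they give the two \textit{smoothings} $\gamma_\nu^+$ and $\gamma_\nu^-$ of $\gamma$ at $\nu$.
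If $\gamma$ is generic with $k$ crossings, then rounding the corners of $\gamma_\nu^\pm$
gives a generic multi-loop with $k-1$ crossings.

The multi-loops $\gamma$ and $\gamma_\nu^\pm$ consist of the same arcs.
Hence the sum of their fillings is a $2$-cycle modulo $2$ relative to $G(\gamma)\cup G(\gamma_\nu^\pm)$.
Denote its degree at $x$ by $\varepsilon_x(\gamma,\nu,\pm)\in\ztwo$.
This is a locally constant function of $x\in L\setminus(G(\gamma)\cup G(\gamma_\nu^\pm))$, and
\begin{equation}\label{eq:eps}
\varepsilon_x(\gamma,\nu,\pm)=\Phi_x(\gamma)+\Phi_x(\gamma_\nu^\pm)\qquad\text{if }x\notin\gamma.
\end{equation}
It depends only on the components of $\gamma$ through $\nu$.
In particular it vanishes unless $x$ and $\nu$ lie in the same $L_i$.

A \textit{pointed homotopy} of $(\gamma,\nu)$ is a homotopy of $\gamma$ together with a continuous family of
double points. It induces homotopies of the two smoothings, and these have the same degrees as the homotopy of $\gamma$.
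By Lemma \ref{lem:filling}, both $[\gamma_\nu^\pm]$ and $\varepsilon_x(\gamma,\nu,\pm)$ are constant
along a pointed homotopy.

Let $M$ be the $\ztwo$-vector space with basis the classes of multi-loops, including the empty class.
For $x\in L\setminus\gl$ and a generic multi-loop $\gamma$, put
\begin{equation}\label{eq:H}
H_x(\gamma)=\sum_{\nu}\Big(\varepsilon_x(\gamma,\nu,+)\,[\gamma_\nu^+]
+\varepsilon_x(\gamma,\nu,-)\,[\gamma_\nu^-]\Big)\in M,
\end{equation}
where $\nu$ runs over the crossings of $\gamma$.
A double point is called \textit{tight} if, after a pointed homotopy,
the one or two components through it are closed geodesics parametrized with constant speed.

\begin{lem}\label{lem:H}
The element $H_x(\gamma)$ depends only on $[\gamma]$.
It does not change if the sum \eqref{eq:H} is restricted to the tight crossings.
\end{lem}

\begin{proof}
Two homotopic generic multi-loops are related by isotopies and by finitely many moves of three kinds:
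passing through a triple point, passing through a tangency, and creating or removing a small kink.
In each of them, the crossings which survive undergo pointed homotopies, so their terms do not change.
The two crossings born at a tangency are both pointed homotopic to the double point of tangency.
So their terms are equal and cancel, and they are simultaneously tight or not.
A small kink may be taken away from $x$, and then \eqref{eq:eps} shows that its term is zero.
Therefore both the full sum and the restricted sum are homotopy invariant.
A contractible component can be moved to a small embedded circle disjoint from the others,
and then deleted without changing either sum.

It remains to compare the two sums on one representative of the class.
Take a small generic perturbation of the geodesic representative.
Each of its crossings is close to a double point of the geodesic representative, hence is tight.
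\end{proof}

We thus obtain a linear map $H_x:M\to M$.
Let $W_\emptyset:M\to\ztwo$ be the linear form equal to $1$ on every class.
For $\undl x=(x_1,\ldots,x_k)\in(L\setminus\gl)^k$, define the \textit{weight}
\begin{equation}\label{eq:W}
W_{\undl x}=W_\emptyset\circ H_{x_1}\circ\ldots\circ H_{x_k}:M\to\ztwo.
\end{equation}

\begin{prop}\label{prop:measure}
Let $\delta=\delta_1+\ldots+\delta_s$, and equip $P=L_1^{\delta_1}\times\ldots\times L_s^{\delta_s}$
with the product of the area measures, normalized to have total mass $1$.
Let $\gamma$ be a generic multi-loop with at most $\delta$ crossings.
\begin{enumerate}
\item If $W_{\undl x}[\gamma]=1$ for some $\undl x\in P$, then $\crs_i[\gamma]=\delta_i$ for all $i$.
\item The set $\{\undl x\in P\,|\,W_{\undl x}[\gamma]=1\}$ has measure at most
$$
\prod_{i=1}^s\frac{\delta_i!}{|\chi(L_i)|^{\delta_i}}.
$$
\end{enumerate}
\end{prop}

\begin{proof}
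If $x\in L_i$, every non-zero term of \eqref{eq:H} removes one crossing lying in $L_i$.
Computing with a minimal representative, we see that $W_{\undl x}[\gamma]=1$
implies $\crs_i[\gamma]\geq\delta_i$ for all $i$. Since $\crs[\gamma]\leq\delta$, this proves (1).

Let $\nu$ be a tight crossing. We claim that
\begin{equation}\label{eq:2pi}
\area\{x\,|\,\varepsilon_x(\gamma,\nu,+)=1\}+\area\{x\,|\,\varepsilon_x(\gamma,\nu,-)=1\}\leq2\pi.
\end{equation}
To see this, we may discard the components which do not pass through $\nu$,
and assume that the remaining ones are geodesic. Then $\Phi_x(\gamma)=0$.
Let $\theta\in[0,\pi]$ be the angle between the two velocities at $\nu$.
Each smoothing is piecewise geodesic with two corners.
The two exterior angles are equal to $\theta$ for one smoothing and to $\pi-\theta$ for the other.
By \eqref{eq:eps} and Lemma \ref{lem:area}, the left side of \eqref{eq:2pi} is at most $2\theta+2(\pi-\theta)$.

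Now we prove (2) by induction on $\delta$, the case $\delta=0$ being trivial.
The set in question is measurable, because the weight is locally constant
as long as no $x_j$ meets a certain finite union of geodesics.
By (1) we may assume that $\gamma$ has exactly $\delta_i$ crossings in each $L_i$.
Suppose that the last coordinate $x_\delta$ ranges over $L_i$.
If $W_{\undl x}[\gamma]=1$, Lemma \ref{lem:H} gives a tight crossing $\nu\in L_i$ and a sign such that
$$
\varepsilon_{x_\delta}(\gamma,\nu,\pm)=1\qquad\text{and}\qquad W_{(x_1,\ldots,x_{\delta-1})}[\gamma_\nu^\pm]=1.
$$
These two conditions involve independent variables.
By \eqref{eq:2pi}, the probabilities of the first one add up, over all $(\nu,\pm)$, to at most
$2\pi\delta_i/\area(L_i)=\delta_i/|\chi(L_i)|$.
The probability of the second one is bounded by the induction hypothesis, with $\delta_i-1$ in place of $\delta_i$.
Multiplying the two bounds gives (2).
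\end{proof}

\subsection{Singular curves in linear systems}\label{subsec:systems}

For a reduced curve $C\subset X$, denote by $\delta(C)$ the sum of the $\delta$-invariants of all its complex
singular points. Recall that a line bundle $\dl$ is \textit{$\delta$-very ample} if
$H^0(\dl)\to H^0(\dl|_Z)$ is onto for every subscheme $Z$ of length $\delta+1$.
We use the following result of Kool-Shende-Thomas.

\begin{prop}[{\cite[Proposition 2.1 and its proof]{kst}}]\label{prop:kst}
Let $\dl$ be $\delta$-very ample, and let $k\leq\delta$.
The $k$-nodal curves form a smooth locus of codimension $k$ in $|\dl|$.
The curves which are not reduced, or satisfy $\delta(C)\geq k$ without being $k$-nodal,
form a locus of codimension greater than $k$.
\end{prop}

By Bertini's theorem, the $\delta$-dimensional subsystems $\Lambda\subset|\dl|$ in a non-empty Zariski open set
have the following properties for all $k\leq\delta$:
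\begin{itemize}
\item every member of $\Lambda$ is reduced;
\item the closed set $V_k=\{C\in\Lambda\,|\,\delta(C)\geq k\}$ has dimension at most $\delta-k$,
and its members which are not $k$-nodal form a set of dimension less than $\delta-k$;
\item $\Lambda$ is transverse to the $k$-nodal locus, so that the nodes of a $k$-nodal member can be
smoothed independently inside $\Lambda$.
\end{itemize}
We call such a system \textit{general}. If $\dl$ is real, general systems are dense among the real ones.

Let $F$ be a real section whose divisor $C$ has finite $\delta_L(C)$.
Denote by $\gamma_F$ the multi-loop formed by the real points of the normalization of $C$ over $L$,
so that $[C]=[\gamma_F]$. The next lemma describes how it varies near a singular point.

\begin{lem}\label{lem:local}
Let $f_u$, $u\in(\rb^n,0)$, be a real analytic deformation of a real isolated plane curve singularity $f_0$.
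Let $B\subset\cb^2$ be a small ball around the singular point.
For small $u$, the sum of the $\delta$-invariants of $\{f_u=0\}$ in $B$ is at most that of $\{f_0=0\}$.
If equality holds, then the real points of the normalization of $\{f_u=0\}$ over $B$ form a union of arcs,
which join the real points of the curve on $\partial B$ in the same way as for $u=0$.
\end{lem}

\begin{proof}
The $\delta$-invariant is upper semicontinuous, and equality defines a complex analytic germ
in the parameter space (see \cite[Chapter II.2]{gls}).
Any real point of this germ close to $0$ is joined to $0$ by a short piecewise analytic real path inside it.
By Teissier's theorem \cite{tei}, the normalization of the total space of a $\delta$-constant family
over a disc is smooth over the disc and normalizes every fiber.
The complex conjugation lifts to this normalization.
Its fixed locus is a proper family of compact $1$-manifolds with boundary over the path,
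hence a trivial one.
\end{proof}

\begin{cor}\label{cor:local}
Let $F_0$ be a real section of $\dl$ with divisor $C_0$ such that $\delta_L(C_0)<\infty$,
and let $N$ be a neighborhood of $C_0\cap L$ in $L$.
For every real section $F$ close enough to $F_0$, with divisor $C$, we have $\delta_L(C)\leq\delta_L(C_0)$.
If $\delta_L(C)=\delta_L(C_0)$, or if $C_0$ is reduced and $\delta(C)=\delta(C_0)$,
then $\gamma_F$ is homotopic to $\gamma_{F_0}$ inside $N$.
\end{cor}

\begin{proof}
The singular points of $C$ in $L$ are close to singular points of $C_0$ in $L$, which gives the inequality.
By semicontinuity, either equality forces equality in Lemma \ref{lem:local} at every singular point of $C_0$ in $L$.
Outside small discs around these points the two real curves are isotopic,
and inside the discs the corresponding arcs are homotopic.
\end{proof}

\section{Parity formula and lower bound}\label{sec:bound}

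\begin{prop}\label{prop:parity}
Let $\dl$ be a $\delta$-very ample real line bundle, and let $\Lambda\subset|\dl|$ be a general real
linear system of dimension $\delta$. Then for every $\undl x\in(L\setminus\gl)^\delta$,
\begin{equation}\label{eq:parity}
\sum_{C}W_{\undl x}[C]=1\quad\text{in }\ztwo,
\end{equation}
where $C$ runs over the real $\delta$-nodal curves of $\Lambda$.
\end{prop}

\begin{proof}
Choose a semialgebraic triangulation of $\rb\Lambda\simeq\rb P^\delta$ in which every $\rb V_k$,
and every set of real $k$-nodal members, is a union of open simplices.
The function $\delta(C)$ is constant on each open simplex $t$.
By Corollary \ref{cor:local} so is the class $[C]$, and we denote it by $[t]$.
For $0\leq k\leq\delta$, consider the chain modulo $2$
$$
c_k=\sum_{t\subset\rb V_k,\ \dim t=\delta-k}W_{(x_1,\ldots,x_k)}[t]\cdot t.
$$
We will show by induction that $c_k$ is a cycle which generates $H_{\delta-k}(\rb\Lambda;\ztwo)$.
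For $k=\delta$ this is formula \eqref{eq:parity}.
The chain $c_0$ is the fundamental cycle. Suppose that the claim holds for some $k<\delta$, and put $x=x_{k+1}$.

{\bf Step 1}: the sign of an equation.
Let $\pi:S^\delta\to\rb\Lambda$ be the double covering by real sections up to positive factors.
Only finitely many classes occur in $\rb\Lambda$.
So there is a disc $U\subset L$ around $x$ which meets none of their geodesics.
Trivialize the real line bundle $\dl$ over $U$. For $F\in S^\delta$, choose $y\in U$ with $F(y)\neq0$, and put
$$
\sigma(F)=(-1)^{\Phi_y(\gamma_F)}\sign F(y).
$$
The divisor of $F$ is reduced, so both factors change sign when $y$ crosses a real branch at a smooth point.
Hence $\sigma(F)$ does not depend on $y$. Clearly $\sigma(-F)=-\sigma(F)$.
Given $F_0$, apply Corollary \ref{cor:local} with a neighborhood $N$ avoiding $y$, and then Lemma \ref{lem:filling}.
We get
\begin{equation}\label{eq:nojump}
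\sigma(F)=\sigma(F_0)\qquad\text{if $F$ is close to $F_0$ and }\delta(C)=\delta(C_0).
\end{equation}
Thus each open simplex $t$ has two lifts $t^+$ and $t^-$, on which $\sigma=+1$ and $\sigma=-1$.
Let $\tilde c_k$ be the chain in $S^\delta$ obtained from $c_k$ by replacing each $t$ by $t^+$.

{\bf Step 2}: the boundary of $\tilde c_k$.
Let $v\subset\rb V_k$ be a simplex of dimension $\delta-k-1$.
Since $c_k$ is a cycle, $v^+$ and $v^-$ have the same coefficient in $\partial\tilde c_k$.
The coefficient of $v^-$ is the sum of the weights $W_{(x_1,\ldots,x_k)}[t]$ over those $(\delta-k)$-simplices
$t\subset\rb V_k$ adjacent to $v$ for which $\sigma$ changes sign in passing from $v$ to $t$.
There are two cases.
\begin{enumerate}
\item The simplex $v$ is not contained in $V_{k+1}$. Then $\delta(C)=k$ on $v$ and on every such $t$.
By \eqref{eq:nojump}, the coefficient is zero.
\item The simplex $v$ is contained in $V_{k+1}$. As $\Lambda$ is general, $v$ consists of $(k+1)$-nodal curves.
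Fix one of them, with equation $F_0$, and put $\gamma=\gamma_{F_0}$.
Near this curve, $V_k$ has $k+1$ smooth branches, each smoothing one node and keeping the others.
A real deformation cannot smooth a non-real node and keep its conjugate.
So the simplices $t$ correspond to the pairs formed by a real node $\nu$ and one of its two real smoothings.
Let $F$ be close to $F_0$ over such a simplex.
If $\nu$ is not a crossing of $\gamma$, then $\gamma_F$ is a small deformation of $\gamma$,
possibly with a small circle added around $\nu$, and $\sigma(F)=\sigma(F_0)$.
If $\nu$ is a crossing of $\gamma$, then $\gamma_F$ is a small deformation of $\gamma_\nu^\pm$.
By \eqref{eq:eps}, and since $\varepsilon_y(\gamma,\nu,\pm)$ is constant for $y\in U$, we have
$$
\sigma(F)=(-1)^{\varepsilon_x(\gamma,\nu,\pm)}\sigma(F_0).
$$
Therefore the coefficient is
$$
\sum_{\nu,\pm}\varepsilon_x(\gamma,\nu,\pm)\,W_{(x_1,\ldots,x_k)}[\gamma_\nu^\pm]
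=W_{(x_1,\ldots,x_{k+1})}[v].
$$
\end{enumerate}
We have proved that $\partial\tilde c_k=\pi^{-1}(c_{k+1})$.

{\bf Step 3}: the transfer sequence.
As in the standard proof of the Borsuk-Ulam theorem, consider the exact sequence of chain complexes modulo $2$
$$
0\longrightarrow C_*(\rb P^\delta)\xrightarrow{\ \pi^{-1}\ }C_*(S^\delta)
\xrightarrow{\ \pi_*\ }C_*(\rb P^\delta)\longrightarrow0.
$$
Step 2 says that $c_{k+1}$ is a cycle, and that its homology class is the image of that of $c_k$
under the connecting homomorphism. This homomorphism
$H_m(\rb P^\delta;\ztwo)\to H_{m-1}(\rb P^\delta;\ztwo)$ is an isomorphism for $1\leq m\leq\delta$,
which completes the induction.
\end{proof}

To pass to an arbitrary linear system, we first make the line bundle ample without changing the real curves.
Embed $X$ in a real projective space with coordinates $z_0,\ldots,z_n$, and put $Q=z_0^2+\ldots+z_n^2$.
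For any real line bundle $\dl$, the bundle $\dl(2m)$ is $\delta$-very ample when $m$ is large.
Since $Q$ has no real zero, the sections $F$ and $Q^mF$ define the same curve in a neighborhood of $\rb X$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $E\subset H^0(\dl)$ be the real vector space defining $\Lambda$, and choose $m$ as above.
Corollary \ref{cor:local}, with $N=L$, gives a neighborhood in $H^0(\dl(2m))$ of each point of the unit sphere of $Q^mE$.
This sphere is compact. Hence we can choose a general real system $\Lambda'\subset|\dl(2m)|$
of dimension $\delta$ whose unit sphere lies in the union of these neighborhoods.

Let $\mathcal S$ be the set of the classes $[C']$ of the real $\delta$-nodal curves $C'\in\Lambda'$
such that $\crs_i[C']=\delta_i$ for all $i$.
Each such $C'$ has $\delta_L(C')=\delta$, and lies in the neighborhood attached to some real $C\in\Lambda$. So
$$
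\delta=\delta_L(C')\leq\delta_L(C)\leq\delta.
$$
Corollary \ref{cor:local} gives $[C]=[C']$.
Thus every class in $\mathcal S$ is realized by a real curve $C\in\Lambda$ with $\delta_L(C)=\delta$.

Let $P=L_1^{\delta_1}\times\ldots\times L_s^{\delta_s}$.
By Proposition \ref{prop:parity} and Proposition \ref{prop:measure}(1),
for almost every $\undl x\in P$ some class in $\mathcal S$ has weight $1$.
Proposition \ref{prop:measure}(2) now gives
$$
1\leq|\mathcal S|\cdot\prod_{i=1}^s\frac{\delta_i!}{|\chi(L_i)|^{\delta_i}},
$$
which is the bound \eqref{eq:main}. Its sum over all $(\delta_1,\ldots,\delta_s)$ is $|\chi(L)|^\delta/\delta!$.

It remains to prove that the constant is optimal.
Let $X$ be the blow-up of $\cb P^1\times\cb P^1$, with its standard real structure,
at $b\geq3$ real points $p_1,\ldots,p_b$ lying in distinct fibers of the first projection $\rho$.
Then $L=\rb X$ is connected and $\chi(L)=-b$. Let $E=\rho^*H^0(\ol(\delta))$, and let $\Lambda'$
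be a general real system close to the one defined by $Q^mE$. It satisfies the hypothesis of the theorem.
We claim that if it is close enough, it realizes at most
$$
\binom{b}{\delta}+O(b^{\delta-1})
$$
classes of crossing number $\delta$, where the implied constant depends only on $\delta$.

Cover $\rb P^1$ by open intervals $I_1,\ldots,I_b$ such that $I_j$ contains $\rho(p_j)$ and no other $\rho(p_l)$.
Let $N_j\subset L$ be the preimage of $I_j$.
Let $S$ be a real horizontal line which avoids all the $p_j$,
and let $S_j$ be the strict transform of the horizontal line through $p_j$.
Cutting $N_j$ along $\rb S$ and $\rb S_j$ gives a disc, so $\pi_1(N_j)$ is free on two generators dual to these arcs.
A non-zero element of $Q^mE$ has at most $\delta$ zeros, counted with multiplicity, on $\rb S$ and on each $\rb S_j$.
By compactness the same is true for the real members of $\Lambda'$.
Using compactness again, we may assume that each real section $F$ of $\Lambda'$ is,
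up to a factor, so close to some $Q^mF_0$ with $F_0\in E$ that one of the following arguments applies.
\begin{enumerate}
\item The form $F_0$ has $\delta$ distinct real roots. Its divisor is reduced, and has one node on each singular fiber
which it contains. If $\crs[\gamma_F]=\delta$, Corollary \ref{cor:local} shows that
this divisor is a union of $\delta$ singular fibers and that $[\gamma_F]=[\gamma_{F_0}]$.
This gives at most $\binom b\delta$ classes.
\item The form $F_0$ has at most $\delta-1$ distinct real roots. Then $\gamma_F$ lies in thin disjoint neighborhoods of
at most $\delta-1$ fibers, each contained in some $N_j$.
In each neighborhood it is described by cyclic words in $\pi_1(N_j)$ of total length at most $2\delta$.
This gives $O(b^{\delta-1})$ classes.
\end{enumerate}
The claim follows. Letting $b$ tend to infinity shows that $1/\delta!$ cannot be increased.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:enum}]
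Passing through a generic point lowers by one the dimension of any family of curves,
and the real configurations with a given number of conjugate pairs are Zariski dense among all configurations.
So the curves through $\undl p$ form a real linear system of dimension $\delta$.
By Proposition \ref{prop:kst}, its members are reduced and satisfy $\delta(C)\leq\delta$,
with equality only for $\delta$-nodal curves. Now apply Theorem \ref{thm:main}.
\end{proof}

We end this section with some applications.

\begin{exa}\label{exa:dp}
Let $X$ be a real del Pezzo surface of degree at least $3$ with $\chi(\rb X)<0$.
Its real part is connected, so the invariants of \cite{shu,bru} are defined only in genus $0$.
The bundle $-K_X$ is very ample, hence $-mK_X$ is $m$-very ample.
For $\delta\leq m$, Corollary \ref{cor:enum} gives at least $|\chi(\rb X)|^\delta/\delta!$
real $\delta$-nodal curves of $|-mK_X|$ through any generic real configuration.
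A real surgery which lowers $\chi(\rb X)$ by $2$ increases this bound.
For the real cubic surfaces with $7$, $15$ and $27$ real lines, which are related by such surgeries,
it is $1/\delta!$, $3^\delta/\delta!$ and $5^\delta/\delta!$.
\end{exa}

\begin{exa}\label{exa:k3}
Let $X$ be a real $K3$ surface whose complex Picard group is generated by an ample class $\dl$ with $\dl^2=2h-2$.
Suppose that $\rb X$ has a component of genus $q\geq2$, and let $0\leq g<h$.
All members of $|\dl|\simeq\cb P^h$ are integral, and those of geometric genus $g'$ form a family of
dimension at most $g'$ (see \cite{ds}).
So the curves through a generic real configuration of $g$ points satisfy the hypothesis of Theorem \ref{thm:main}
with $\delta=h-g$, although $\dl$ need not be $\delta$-very ample. At least
$$
\frac{(2q-2)^{h-g}}{(h-g)!}
$$
of them are real curves of genus $g$ with crossing number $h-g$.
For $q=10$ and $h-g=18$ this is more than $6\cdot10^6$.
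\end{exa}

\begin{exa}\label{exa:tri}
Let $X\subset\cb P^3$ be a generic real surface of degree $d\geq3$, and let $\Lambda$ be the system of its plane sections.
Restriction of forms of degree $d$ to a plane is onto, and $\ol_{\cb P^2}(d)$ is $3$-very ample.
By Proposition \ref{prop:kst}, having a given plane section which is not reduced, or has $\delta(C)\geq3$
without being $3$-nodal, imposes at least four conditions on $X$. Since planes depend on three parameters,
$X$ has no such section.
Hence at least $|\chi(L)|^3/6$ real planes are tangent to $\rb X$ at three saddle points.
By Salmon's formula \cite{sal}, the number of complex tritangent planes is
$$
t(d)=\tfrac16\,d(d-2)(d^7-4d^6+7d^5-45d^4+114d^3-111d^2+548d-960).
$$
The maximal surfaces constructed by Viro \cite{vir} (see also \cite{ite}) have a real component $L$ with
$$
|\chi(L)|=\tfrac13(2d^3-6d^2+7d)-2.
$$
For every generic surface with such a component, we obtain the following values.
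\begin{center}
\begin{tabular}{|c|c|c|c|c|}
\hline
$d$ & 3 & 4 & 5 & 6\\
\hline
$|\chi(L)|$ & 5 & 18 & 43 & 84\\
\hline
real tritangent planes, at least & 21 & 972 & 13252 & 98784\\
\hline
$t(d)$ & 45 & 3200 & 56575 & 449520\\
\hline
\end{tabular}
\end{center}
As $d$ tends to infinity, the ratio of the last two rows tends to $8/27$.
\end{exa}

\section{Appendix: lower bound in the smooth case}

In this Appendix, $L$ is a closed connected smooth surface with $\chi(L)<0$, and $\xi$ is a real line bundle on $L$.
A smooth section $F$ of $\xi$ is of \textit{finite type} if each of its singular zeros has finite Milnor number.
Near such a zero, $F$ is a polynomial in suitable smooth coordinates by the finite determinacy theorem \cite{bl}.
So the multi-loop $\gamma_F$ and the sum $\delta_L(F)$ of the $\delta$-invariants are defined as before.

\begin{thm}\label{thm:smooth}
Let $E$ be a $(\delta+1)$-dimensional space of smooth sections of $\xi$.
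Suppose that every non-zero $F\in E$ is of finite type and satisfies $\delta_L(F)\leq\delta$.
Then the sections $F\in E$ with $\delta_L(F)=\crs[\gamma_F]=\delta$ realize at least
$|\chi(L)|^\delta/\delta!$ distinct classes.
\end{thm}

\begin{proof}
The proof of the lower bound in Theorem \ref{thm:main} uses two facts about the given system:
it can be approximated by general algebraic systems, and the statements about $\delta_L$ in Corollary \ref{cor:local}
hold near each of its members. We check both for the $C^\infty$ topology.

{\bf Step 1}:
By \cite{bt}, the surface $L$ has a non-singular real algebraic model on which $\xi$ is algebraic.
Taking a projective closure and resolving its singularities, we may assume that $L=\rb X$
and that $\xi$ is the real part of a real line bundle $\dl$ on $X$.
The sections $F/Q^m$, with $m\geq0$ and $F$ a real section of $\dl(2m)$, span every fiber of $\xi$.
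They form a module over the ring generated by the functions $z_iz_j/Q$, and these functions embed $L$ in a Euclidean space.
By the Weierstrass theorem, these sections are dense in the space of smooth sections.
Since $m$ can be increased at will, $E$ is a limit of general algebraic systems.

{\bf Step 2}:
Let $F_0$ be of finite type. We claim that every $F$ close enough to $F_0$ is of finite type and satisfies
$\delta_L(F)\leq\delta_L(F_0)$, and that equality implies $[\gamma_F]=[\gamma_{F_0}]$.
Otherwise there is a sequence of counterexamples converging to $F_0$.
A subsequence has the form $F_{t_j}$ with $t_j\to0$, where $F_t$ is a smooth one-parameter family
(see the special curve lemma in \cite[Section 2]{km}).
By the versal unfolding theorem \cite{bl}, near each singular zero of $F_0$ we can write
$F_t=f_{u(t)}\circ\varphi_t$. Here $f_u$ is a polynomial unfolding, $u(0)=0$,
and $\varphi_t$ is a smooth family of local coordinate systems.
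Lemma \ref{lem:local} applies to $f_u$, and the proof of Corollary \ref{cor:local}
shows that $F_t$ is not a counterexample for small $t$. This is a contradiction.
\end{proof}

\begin{exa}
Let $L\subset\rb P^3$ be a generically embedded closed connected surface with $\chi(L)<0$.
The singularities of a singular plane section form one of the combinations
$A_1$, $A_2$, $A_3$, $2A_1$, $A_1+A_2$, $3A_1$ (see \cite{bruce}).
Only the last has $\delta$-invariant $3$, and the others have smaller $\delta$-invariant.
By Theorem \ref{thm:smooth}, at least $|\chi(L)|^3/6$ planes are tangent to $L$ at three saddle points.
\end{exa}

\begin{thebibliography}{99}

\bibitem{ak} H. Alpert and G. Katz, \textit{Using simplicial volume to count multi-tangent trajectories of traversing vector fields}, Geom. Dedicata 180 (2016).

\bibitem{bt} R. Benedetti and A. Tognoli, \textit{On real algebraic vector bundles}, Bull. Sci. Math. 104 (1980).

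\bibitem{bl} Th. Br\"ocker and L. Lander, \textit{Differentiable germs and catastrophes}, Cambridge University Press, 1975.

\bibitem{bruce} J. W. Bruce, \textit{The duals of generic hypersurfaces}, Math. Scand. 49 (1981).

\bibitem{bru} E. Brugall\'e, \textit{Surgery of real symplectic fourfolds and Welschinger invariants}, J. Singul. 17 (2018).

\bibitem{ct} F. Costantino and D. Thurston, \textit{$3$-manifolds efficiently bound $4$-manifolds}, J. Topol. 1 (2008).

\bibitem{ds} Th. Dedieu and E. Sernesi, \textit{Equigeneric and equisingular families of curves on surfaces}, Publ. Mat. 61 (2017).

\bibitem{dk} A. Degtyarev and V. Kharlamov, \textit{Topological properties of real algebraic varieties: du c\^ot\'e de chez Rokhlin}, Russian Math. Surveys 55 (2000).

\bibitem{ding} Y. Ding, \textit{Higher genus Welschinger invariants under real surgeries}, arXiv:1710.03603.

\bibitem{gol} W. Goldman, \textit{Invariant functions on Lie groups and Hamiltonian flows of surface group representations}, Invent. Math. 85 (1986).

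\bibitem{gls} G.-M. Greuel, C. Lossen and E. Shustin, \textit{Introduction to singularities and deformations}, Springer, 2007.

\bibitem{gro} M. Gromov, \textit{Singularities, expanders and topology of maps. Part 1: Homology versus volume in the spaces of cycles}, Geom. Funct. Anal. 19 (2009).

\bibitem{ite} I. Itenberg, \textit{Topology of real algebraic $T$-surfaces}, Rev. Mat. Univ. Complut. Madrid 10 (1997).

\bibitem{iks} I. Itenberg, V. Kharlamov and E. Shustin, \textit{Welschinger invariant and enumeration of real rational curves}, Int. Math. Res. Not. (2003); arXiv:math/0303378.

\bibitem{kr} V. Kharlamov and R. R\u{a}sdeaconu, \textit{Counting real rational curves on $K3$ surfaces}, Int. Math. Res. Not. (2015).

\bibitem{kne} H. Kneser, \textit{Die kleinste Bedeckungszahl innerhalb einer Klasse von Fl\"achenabbildungen}, Math. Ann. 103 (1930).

\bibitem{kst} M. Kool, V. Shende and R. P. Thomas, \textit{A short proof of the G\"ottsche conjecture}, Geom. Topol. 15 (2011), 397--406.

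\bibitem{km} A. Kriegl and P. W. Michor, \textit{The convenient setting of global analysis}, American Mathematical Society, 1997.

\bibitem{sal} G. Salmon, \textit{A treatise on the analytic geometry of three dimensions}, 4th edition, Dublin, 1882.

\bibitem{shu} E. Shustin, \textit{On higher genus Welschinger invariants of del Pezzo surfaces}, Int. Math. Res. Not. (2015); arXiv:1404.1628.

\bibitem{ss} E. Shustin and U. Sinichkin, \textit{Refined enumerative invariants and mixed Welschinger invariants}, arXiv:2603.11209.

\bibitem{tei} B. Teissier, \textit{R\'esolution simultan\'ee I: Familles de courbes}, Lecture Notes in Math. 777, Springer, 1980.

\bibitem{tur} V. Turaev, \textit{Skein quantization of Poisson algebras of loops on surfaces}, Ann. Sci. \'Ecole Norm. Sup. 24 (1991).

\bibitem{vir} O. Viro, \textit{Construction of $M$-surfaces}, Funct. Anal. Appl. 13 (1979).

\bibitem{wel} J.-Y. Welschinger, \textit{Invariants of real symplectic $4$-manifolds and lower bounds in real enumerative geometry}, Invent. Math. 162 (2005).

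\end{thebibliography}

\end{document}
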